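\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dz}{\,{\rm d}z}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\data}{\textnormal{\texttt{data}}}
\newcommand{\snr}[1]{\lvert #1\rvert}
\newcommand{\nr}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diver}{div}

\title{Intrinsic gradient bounds at arbitrary anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K92, 35B65, 35J70, 49N60}
\keywords{Regularity, Anisotropic diffusion, Nonuniform ellipticity, Schauder estimates}

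\begin{document}

\begin{abstract}
We prove that bounded weak solutions of $\partial_t u=\sum_i\partial_i(\snr{\partial_i u}^{p_i-2}\partial_i u)$ are continuous, and locally Lipschitz in space, for every choice of the exponents $p_i\in(1,\infty)$. The same holds with H\"older continuous coefficients, variable exponents and fully anisotropic Orlicz growth, with no bound on the gap between the growth rates. Schauder estimates for degenerate orthotropic elliptic equations follow.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}\label{intro}
\noindent Diffusion in a medium that obeys a different power law along each axis is described by the equation
\begin{equation}\label{proto}
\partial_t u-\sum_{i=1}^n\partial_i\big(\snr{\partial_i u}^{p_i-2}\partial_i u\big)=0,\qquad\quad 1<p_1\le\dots\le p_n<\infty .
\end{equation}
Solutions can be constructed by the monotonicity methods in Lions's book \cite{lio69}. Their local regularity is much less understood than for the parabolic $p$-Laplacian \cite{dib93}, for two reasons. The eigenvalues $(p_i-1)\snr{\partial_i u}^{p_i-2}$ of the linearized operator may vanish or blow up as soon as one partial derivative is zero, so that the ellipticity ratio can be infinite even where the gradient is large. Moreover, the energy
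\begin{equation}\label{energy}
w\mapsto\int_\Omega\sum_{i=1}^n\frac{1}{p_i}\snr{\partial_i w}^{p_i}\dx
\end{equation}
grows at different rates in different directions. Giaquinta \cite{gia87} and Marcellini \cite{mar91} showed that \eqref{energy} may have unbounded minimizers when the exponents are far apart. Conditions that exclude this behavior can be found in \cite{cia00,dmv19}. For general exponents, the question is whether \emph{bounded} solutions are regular.

In the stationary case, Ural'tseva \& Urdaletova \cite{uu84} obtained gradient bounds for $p_1\ge4$ and $p_n<2p_1$; see Demengel \cite{dem17} for a viscosity approach under another gap condition. Bousquet, Brasco, Leone \& Verde \cite{bblv18} treated equal exponents $p\ge 2$. Bousquet \& Brasco \cite{bb20} then proved that bounded minimizers of \eqref{energy} are locally Lipschitz whenever $p_1\ge2$, and Bousquet, Brasco \& Leone \cite{bbl24} did the same for $p_n\le2$. These theorems leave out the mixed range $p_1<2<p_n$.\footnote{A stationary gradient bound for all $p_i>1$ is stated by Lieberman \cite{lie05}. A difficulty with its proof is pointed out in \cite{bb20}.} Recently, Lee, Ok \& Stroffolini obtained Lipschitz bounds for orthotropic integrals built on a single $N$-function \cite{los26a}, and H\"older continuity of the gradient for Lipschitz minimizers of \eqref{energy} with $p_1\ge2$ \cite{los26b}.

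Less is known about the evolution. Interior gradient bounds were proved in \cite{bblv23} for $p_1=\dots=p_n\ge2$. For different exponents, even continuity is a well-known problem. Ciani, Mosconi \& Vespri \cite{cmv23} derived H\"older continuity from a Harnack inequality in the range
\begin{equation}\label{cmv}
2<p_1\le p_n<\bar p\Big(1+\frac1n\Big),\qquad \bar p<n,
\end{equation}
where $\bar p$ is the harmonic mean of the $p_i$'s, and Liouville theorems in this range are due to Ciani \& Guarnotta \cite{cg23}. We refer to Feo, V\'azquez \& Volzone \cite{fvv21} for the fast diffusion regime, and to Tersenov \& Tersenov \cite{tt17} for the existence of Lipschitz solutions with regular initial and boundary data. All the interior continuity results for \eqref{proto} that we know of restrict the exponents.

Coefficients add a further obstruction. For general integrals with $(p,q)$-growth and $\alpha$-H\"older dependence on $x$, bounded minimizers may be discontinuous if $q>p+\alpha$ \cite{elm04,fmm04}. Accordingly, the nonuniformly elliptic Schauder theory of De Filippis \& Mingione \cite{dm23,dm25}, and its intrinsic version at nearly linear growth by De Filippis, De Filippis \& H\"ast\"o \cite{ddh26}, require the ellipticity ratio to grow at most like a small power of the gradient. They do not apply to \eqref{energy}.

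In this paper we show that, for \eqref{proto} and its nonautonomous versions, no restriction on the exponents is needed. We consider scalar equations of the form
\begin{equation}\label{eq}
\partial_t u-\diver A(x,t,Du)=f\qquad\mbox{in }\ \Omega_T:=\Omega\times(0,T),
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, and $f\in L^\infty_{\loc}(\Omega_T)$. The vector field $A$ is controlled by a function $\Phi(x,t,\xi)$ that is convex in $\xi$, as described in Section \ref{sa}. For \eqref{proto} we take $\Phi=\sum_i\snr{\xi_i}^{p_i}$.

\begin{definition}\label{defsol}
A function $u\in L^\infty_{\loc}(\Omega_T)$ is a locally bounded weak solution of \eqref{eq} if it has a weak spatial gradient $Du$ with $\Phi(\cdot,Du)\in L^1_{\loc}(\Omega_T)$, and \eqref{eq} holds in the sense of distributions. Solutions of the corresponding elliptic equation are regarded as solutions that do not depend on time.
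\end{definition}

\noindent Our first result settles the continuity problem for \eqref{proto}, with a gradient estimate that respects all the scalings of the equation.

\begin{theorem}\label{t1}
Let $p_1,\dots,p_n\in(1,\infty)$ be arbitrary, and let $u$ be a locally bounded weak solution of \eqref{proto}. Then $u$ is locally Lipschitz continuous in space and locally $1/2$-H\"older continuous in time. Moreover, let
$$
\mathcal Q:=\prod_{i=1}^n(x_{0,i}-r_i,x_{0,i}+r_i)\times(t_0-r_0,t_0]\Subset\Omega_T,\qquad\quad \omega:=\osc_{\mathcal Q}u,
$$
and let $\mathcal Q/2$ be the box obtained by halving $r_0,\dots,r_n$. Then
\begin{equation}\label{box}
\sum_{i=1}^n\nr{\partial_i u}_{L^\infty(\mathcal Q/2)}^{p_i}\le c\left[\sum_{i=1}^n\Big(\frac{\omega}{r_i}\Big)^{p_i}+\frac{\omega^2}{r_0}\right]
\end{equation}
holds with $c\equiv c(n,p_1,\dots,p_n)$. In particular, bounded weak solutions in $\R^n\times(-\infty,T)$ are constant.
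\end{theorem}

\noindent Theorem \ref{t1} includes the stationary mixed range. Next, we allow coefficients and variable exponents, as in the equations studied by Antontsev \& Shmarev \cite{as15}:
\begin{equation}\label{var}
\partial_t u-\sum_{i=1}^n\partial_i\big(a_i(x,t)\snr{\partial_i u}^{p_i(x,t)-2}\partial_i u\big)=f .
\end{equation}
Here $\Phi=\sum_i\snr{\xi_i}^{p_i(x,t)}$, and the coefficients are measurable functions such that
\begin{equation}\label{coef}
L^{-1}\le a_i\le L,\qquad\quad\snr{a_i(x_1,t)-a_i(x_2,t)}\le L\snr{x_1-x_2}^\alpha
\end{equation}
for some $L\ge1$ and $\alpha\in(0,1]$.

\begin{theorem}\label{t2}
Assume \eqref{coef}, and let $p_i\colon\Omega_T\to(1,\infty)$ be locally H\"older continuous. Then every locally bounded weak solution of \eqref{var} is locally Lipschitz continuous in space and locally $1/2$-H\"older continuous in time.
\end{theorem}

\noindent There is no relation between $\alpha$, $n$ and the exponents. This does not contradict \cite{elm04,fmm04}, where the coefficient vanishes and thereby changes the growth of the integrand. Combining Theorem \ref{t2} with the constant coefficient estimate of \cite{los26b}, we obtain a Schauder theorem without gap conditions.

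\begin{theorem}\label{t3}
Let $2\le p_1\le\dots\le p_n<\infty$ be constants and let $a_i\equiv a_i(x)$ satisfy \eqref{coef}. Then every locally bounded weak solution of
\begin{equation}\label{ell}
\sum_{i=1}^n\partial_i\big(a_i(x)\snr{\partial_i u}^{p_i-2}\partial_i u\big)=0\qquad\mbox{in }\ \Omega
\end{equation}
belongs to $C^{1,\alpha_*}_{\loc}(\Omega)$, for some $\alpha_*\equiv\alpha_*(n,p_n,\alpha)\in(0,1)$.
\end{theorem}

\noindent The Lipschitz bounds do not use the fact that the operator splits along the coordinate axes. They are special cases of the following theorem, which also covers fully anisotropic Orlicz growth of the kind considered in \cite{cia00}; see Section \ref{mode}.

\begin{theorem}\label{mt}
Assume \eqref{p1}--\eqref{a3}, and let $u$ be a locally bounded weak solution of \eqref{eq}. Then $u$ is locally Lipschitz continuous in space and locally $1/2$-H\"older continuous in time. For every cylinder $Q_r\Subset\Omega_T$ with $r\le1$ we have
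\begin{equation}\label{main}
\nr{Du}_{L^\infty(Q_{r/2})}\le\frac{c}{r^{\mathtt d}}\Big(1+\osc_{Q_r}u+\nr{f}_{L^\infty(Q_r)}\Big)^{\mathtt d},
\end{equation}
where $c\equiv c(\data)$ and $\mathtt d\equiv\mathtt d(p,q)$.
\end{theorem}

\noindent Boundedness cannot be dropped, by \cite{gia87,mar91}. The range of exponents in Theorem \ref{t1} cannot be enlarged either: if $p_1=1$, every absolutely continuous function of $x_1$ with positive derivative is a solution. We do not address coefficients that are only measurable in space, nor the continuity of $Du$ beyond Theorem \ref{t3}.

The proof starts from the scheme of \cite{ddh26}, which builds on \cite{dm23,dm25}. There, the gradient is measured by an intrinsic function modelled on the operator. The supremum of this function is used to renormalize a Caccioppoli inequality of fractional order on level sets, in which the H\"older continuity of the coefficients plays the role of differentiability. The supremum is reabsorbed after a De Giorgi type iteration. In \cite{ddh26} the renormalization costs a power of the ellipticity ratio, which is not finite here. We therefore make two changes.
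\begin{itemize}
\item We renormalize by a change of variables. If $\lambda$ is the supremum of $\Phi(\cdot,Du)$, we map the John ellipsoid of the convex body $\{\Phi\lesssim\lambda\}$ to a ball and rescale time by $\lambda$. The gap between the growth rates then has no further effect. This combines DiBenedetto's intrinsic scaling \cite{dib93} with the affine normalization familiar from the Monge--Amp\`ere equation. For \eqref{proto} it amounts to the anisotropic scaling used in \cite{cmv23}.
\item We write the fractional Caccioppoli inequality for the difference quotients $w_h$ of the solution, and use it only above the level $\sup w_{2h}$. Such a level set of $w_h$ is disjoint from its translate by the step $h$. As a result, finitely many De Giorgi steps give $\sup w_h\le\sup w_{2h}+ch^\beta$ on a slightly smaller cylinder, and these errors can be summed over dyadic values of $h$.
\end{itemize}
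Testing with nonlinear functions of finite differences is the basis of the fractional Moser iterations in \cite{bls18,dm25}. Koch \& Sch\"affner \cite{ks25} proved gradient estimates in Lebesgue spaces for operators of $p$-growth that, like ours, lack strong monotonicity. The passage from step $2h$ to step $h$ is a classical device, see \cite[Lemma 5.6]{cc95}, and the summable increments play the part of the concave modulus in the method of Ishii \& Lions \cite{il90}.

\subsubsection*{Outline of the paper} Section \ref{pre} contains notation, standard tools and the structural assumptions. In Section \ref{mode} we check these assumptions on the models and deduce Theorems \ref{t1} and \ref{t2} from Theorem \ref{mt}. In Section \ref{corr} we regularize the equation within the same structural class. Sections \ref{norm} and \ref{lip} contain the a priori estimates, first for normalized equations and then in general. Theorem \ref{mt} is proved in Section \ref{appr}, and Theorem \ref{t3} in Section \ref{sch}.

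\section{Preliminaries}\label{pre}

\subsection{Notation} Points of $\R^{n+1}$ are written $z=(x,t)$, and $D$ is the gradient in $x$. The parabolic distance and the backward cylinders are
$$
d(z_1,z_2):=\max\big\{\snr{x_1-x_2},\snr{t_1-t_2}^{1/2}\big\},\qquad Q_r(z_0):=B_r(x_0)\times(t_0-r^2,t_0].
$$
We omit the vertex $z_0$ when it is clear, and an equation in $Q_r$ is understood in its interior. Note that $Q_\varrho(z)\subset Q_{r+\varrho}$ whenever $z\in Q_r$. Oscillations are essential oscillations, and continuity statements refer to a suitable representative. The letter $c$ stands for a constant larger than one that may change from line to line. With the parameters of Section \ref{sa}, we set
$$
\data:=(n,p,q,m,\alpha,L).
$$

\subsection{Basic tools} We first recall why Lipschitz bounds in space give continuity in time.

\begin{lemma}\label{time}
Let $v\in L^\infty(Q_1)$ solve $\partial_t v=\diver V+g$ in $Q_1$, with $\snr{Dv},\snr{V},\snr{g}\le\Lambda$. Then $\snr{v(z_1)-v(z_2)}\le c(n)\Lambda\, d(z_1,z_2)$ for all $z_1,z_2\in Q_{7/8}$.
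\end{lemma}
\begin{proof}
Let $v^\varrho$ be the mollification of $v$ in space at scale $\varrho\le1/8$. In $Q_{7/8}$ we have $\snr{v-v^\varrho}\le\Lambda\varrho$ and $\snr{Dv^\varrho}\le\Lambda$, and the equation gives $\snr{\partial_t v^\varrho}\le c\Lambda/\varrho$. Thus $v$ is a uniform limit of Lipschitz functions, and the estimate follows by taking $\varrho=d(z_1,z_2)/16$.
\end{proof}

\noindent The next two statements are John's theorem \cite{joh48} and the iteration lemma from \cite{gg82}.

\begin{lemma}\label{john}
Let $K\subset\R^n$ be a compact convex set with nonempty interior and $K=-K$. There is a symmetric positive definite matrix $S$ such that $S(\bar B_{1/\sqrt n})\subset K\subset S(\bar B_1)$.
\end{lemma}

\begin{lemma}\label{iter}
Let $\mathcal M\colon[R_2,R_1]\to[0,\infty)$ be bounded and let $a,\gamma>0$. If $\mathcal M(r_2)\le\mathcal M(r_1)/2+a(r_1-r_2)^{-\gamma}$ for all $R_2\le r_2<r_1\le R_1$, then $\mathcal M(R_2)\le c(\gamma)a(R_1-R_2)^{-\gamma}$.
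\end{lemma}

\noindent We also need qualitative information on smooth, nondegenerate equations with standard growth.

\begin{lemma}\label{std}
Let $B$ be a ball, $\mathcal C=B\times(t_1,t_2)$ and $\gamma\ge2$. Let $a\in C^1(\bar{\mathcal C}\times\R^n,\R^n)$ satisfy, for some $C\ge1$,
$$
\begin{cases}
\ \snr{a(z,\xi)}+\snr{\partial_x a(z,\xi)}+(1+\snr\xi)\snr{\partial_\xi a(z,\xi)}\le C(1+\snr\xi)^{\gamma-1}\\[3pt]
\ \langle\partial_\xi a(z,\xi)\zeta,\zeta\rangle\ge C^{-1}(1+\snr\xi)^{\gamma-2}\snr\zeta^2 .
\end{cases}
$$
Given $v_0,g\in C^\infty(\bar{\mathcal C})$, the equation $\partial_t v-\diver a(z,Dv)=g$ has a weak solution
$$
v\in C([t_1,t_2];L^2(B))\cap\big(v_0+L^\gamma(t_1,t_2;W^{1,\gamma}_0(B))\big),\qquad v(\cdot,t_1)=v_0(\cdot,t_1),
$$
and $Dv\in L^\infty_{\loc}(\mathcal C,\R^n)$.
\end{lemma}
\noindent For existence see \cite[Chapter 2]{lio69}. The gradient bound is the case of equal exponents of the Lipschitz estimate in \cite{bdm13}; see also \cite[Chapter VIII]{dib93}. The smooth function $g$ can be written as a divergence and included in $a$.

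\subsection{Structural assumptions}\label{sa} We fix numbers $1<p\le q<\infty$, $m\ge1$, $\alpha\in(0,1]$ and $L\ge1$, with no further relation among them. Increasing $q$ weakens the conditions below, so we always take $q\ge2$.

\subsection*{The control function} Let $\Phi\colon\Omega_T\times\R^n\to[0,\infty)$ be measurable in the first variable, and even and convex in the second. We assume that
\begin{equation}\label{p1}
\begin{cases}
\ L^{-1}\le\Phi(z,\nu)\le L&\mbox{if }\ \snr\nu=1\\[3pt]
\ s^p\Phi(z,\xi)\le\Phi(z,s\xi)\le s^q\Phi(z,\xi)&\mbox{if }\ s\ge1
\end{cases}
\end{equation}
for all $z\in\Omega_T$ and $\xi\in\R^n$. We also require the log-H\"older condition
\begin{equation}\label{p2}
1+\Phi(z_1,\xi)\le L(1+\snr\xi)^{\frac{L}{\log(e+1/d(z_1,z_2))}}\big(1+\Phi(z_2,\xi)\big)
\end{equation}
for $z_1\neq z_2$, which is automatic when $\Phi$ does not depend on $z$. We abbreviate
$$
\Psi(z,\xi,\zeta):=1+\Phi(z,\xi)+\Phi(z,\zeta).
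$$

\subsection*{Growth and monotonicity} The Carath\'eodory field $A\colon\Omega_T\times\R^n\to\R^n$ satisfies
\begin{equation}\label{a1}
A(z,0)=0,\qquad\quad\snr{\langle A(z,\xi),\zeta\rangle}\le L\Psi(z,\xi,\zeta)
\end{equation}
and
\begin{equation}\label{a2}
\langle A(z,\xi)-A(z,\zeta),\xi-\zeta\rangle\ge\frac1L\,\frac{\Phi(z,\xi-\zeta)^m}{\Psi(z,\xi,\zeta)^{m-1}}
\end{equation}
for all $z\in\Omega_T$ and $\xi,\zeta\in\R^n$. It need not be differentiable, nor a gradient.

\subsection*{Oscillation in space} For points $z_1=(x_1,t)$ and $z_2=(x_2,t)$ on the same time level,
\begin{equation}\label{a3}
\snr{\langle A(z_1,\xi)-A(z_2,\xi),\zeta\rangle}\le L\snr{x_1-x_2}^\alpha\log(e+\snr\xi)\big[\Psi(z_1,\xi,\zeta)+\Psi(z_2,\xi,\zeta)\big].
\end{equation}

\noindent We shall often use the following consequences of convexity, \eqref{p1} and \eqref{a1}:
\begin{equation}\label{cons}
\begin{cases}
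\ \Phi(z,\xi+\zeta)\le2^q\big(\Phi(z,\xi)+\Phi(z,\zeta)\big),\qquad\Phi(z,\xi)\le L(1+\snr\xi^q)\\[3pt]
\ \snr\xi^p\le L\Phi(z,\xi)\ \mbox{ if }\ \snr\xi\ge1,\qquad\snr\xi\le L\big(1+\Phi(z,\xi)\big)\\[3pt]
\ \snr{A(z,\xi)}\le2L^2\big(1+\Phi(z,\xi)\big).
\end{cases}
\end{equation}

\section{Models}\label{mode}
\noindent Let $P_1,\dots,P_k$ be constant matrices with $n$ columns and $\bigcap_j\ker P_j=\{0\}$. Let $\varphi_j(z,\cdot)\in C^1[0,\infty)\cap C^2(0,\infty)$ have positive derivative on $(0,\infty)$ and satisfy
\begin{equation}\label{phi}
\varphi_j(z,0)=0,\qquad\varphi_j(z,1)=1,\qquad p-1\le\frac{s\varphi_j''(z,s)}{\varphi_j'(z,s)}\le q-1 .
\end{equation}
With coefficients $a_j$ as in \eqref{coef}, we set
\begin{equation}\label{model}
\Phi(z,\xi):=\sum_{j=1}^k\varphi_j(z,\snr{P_j\xi}),\qquad A(z,\xi):=\sum_{j=1}^ka_j(z)\varphi_j'(z,\snr{P_j\xi})\frac{P_j^{\rm T}P_j\xi}{\snr{P_j\xi}},
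\end{equation}
where a term is zero if $P_j\xi=0$. We consider two types of summands:
\begin{itemize}
\item \emph{Orlicz terms}, where $\varphi_j$ does not depend on $z$;
\item \emph{variable powers} $\varphi_j(z,s)=s^{p_j(z)}$, with $p\le p_j\le q$ and $\snr{p_j(z_1)-p_j(z_2)}\le Ld(z_1,z_2)^\alpha$.
\end{itemize}
Besides the orthotropic operators, this family contains the Euler--Lagrange operators of integrands such as
$$
\snr{Dw}^{p}+\sum_{i=1}^na_i(x)\snr{\partial_iw}^{q_i}\qquad\mbox{and}\qquad\varphi_1(\snr{\partial_1w})+\varphi_2(\snr{\partial_2w})+\varphi_3(\snr{\partial_1w-\partial_2w}),
$$
the latter for $n=2$. In this section constants may also depend on $k$ and on the matrices $P_j$.

\subsection{Verification of \eqref{p1} and \eqref{p2}} Integrating \eqref{phi} gives $p\varphi_j\le s\varphi_j'\le q\varphi_j$, hence the second line of \eqref{p1}. The first line follows because $\max_j\snr{P_j\nu}$ is bounded away from zero on the unit sphere. Condition \eqref{p2} only concerns the variable powers, for which
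$$
1+s^{p_j(z_1)}\le2(1+s)^{\snr{p_j(z_1)-p_j(z_2)}}\big(1+s^{p_j(z_2)}\big),\qquad\snr{p_j(z_1)-p_j(z_2)}\le\frac{c}{\log(e+1/d(z_1,z_2))}.
$$

\subsection{Verification of \eqref{a1} and \eqref{a2}} As $\varphi_j'$ is increasing, we have
\begin{equation}\label{young}
\varphi_j'(z,s)\tilde s\le q\big(\varphi_j(z,s)+\varphi_j(z,\tilde s)\big)\qquad\mbox{for all }\ s,\tilde s\ge0,
\end{equation}
which gives \eqref{a1}. Next, set $s_j:=\snr{P_j\xi}+\snr{P_j\zeta}$ and $d_j:=\snr{P_j(\xi-\zeta)}\le s_j$, and discard the indices with $s_j=0$. The standard monotonicity inequality for $N$-functions \cite[Lemma 3]{de08} reads
$$
\langle A(z,\xi)-A(z,\zeta),\xi-\zeta\rangle\ge\frac1c\sum_j\varphi_j(z,s_j)\frac{d_j^2}{s_j^2}.
$$
By convexity $\varphi_j(z,d_j)\le\varphi_j(z,s_j)d_j/s_j$. Since also $\varphi_j(z,s_j)\le c\Psi(z,\xi,\zeta)$, the last sum is at least
$$
\sum_j\frac{\varphi_j(z,d_j)^2}{\varphi_j(z,s_j)}\ge\frac{\Phi(z,\xi-\zeta)^2}{c\Psi(z,\xi,\zeta)}.
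$$
Thus \eqref{a2} holds with $m=2$.

\subsection{Verification of \eqref{a3}} The oscillation of the factors $a_j$, or $a_jp_j$ for the variable powers, is controlled by their H\"older continuity and \eqref{young}. It remains to treat the exponents. With $s:=\snr{P_j\xi}$, $\tilde s:=\snr{P_j\zeta}$ and $\pi_l:=p_j(z_l)$, the mean value theorem gives
$$
\snr{s^{\pi_1-1}-s^{\pi_2-1}}\tilde s\le L\snr{x_1-x_2}^\alpha\snr{\log s}\big(s^{\pi_1-1}+s^{\pi_2-1}\big)\tilde s .
$$
If $s\le1$, we use $\snr{\log s}s^{p-1}\le c$ and $\tilde s\le1+\tilde s^{\pi_1}$. If $s>1$, we use $\log s\le c\log(e+\snr\xi)$ and \eqref{young}. In both cases \eqref{a3} follows.

\subsection{Proof of Theorems \ref{t1} and \ref{t2}} Take $P_i\xi=\xi_i$, $\varphi_i=s^{p_i(z)}$ and coefficients $a_i/p_i$ in \eqref{model}. On each relatively compact subcylinder the assumptions of Theorem \ref{mt} hold, possibly with a smaller $\alpha$. This proves Theorem \ref{t2} and the first assertion of Theorem \ref{t1}.

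To obtain \eqref{box}, we may assume $\omega>0$. We set $\lambda:=\sum_i(2\omega/r_i)^{p_i}+2\omega^2/r_0$ and, for $(\bar x,\bar t)\in\mathcal Q/2$,
$$
v(y,s):=\frac1\omega\,u\big(\bar x_1+\omega\lambda^{-1/p_1}y_1,\dots,\bar x_n+\omega\lambda^{-1/p_n}y_n,\bar t+\omega^2\lambda^{-1}s\big).
$$
This change of variables maps $Q_1(0)$ into $\mathcal Q$ and multiplies every term of \eqref{proto} by $\omega/\lambda$. Hence $v$ solves \eqref{proto} in a neighborhood of $\bar Q_1$, and $\osc_{Q_1}v\le1$. By \eqref{main} we have $\snr{Dv}\le c$ in $Q_{1/2}$, that is, $\snr{\partial_iu}^{p_i}\le c\lambda$ on the image of $Q_{1/2}$. Countably many such images cover $\mathcal Q/2$, and \eqref{box} follows. For a bounded solution in $\R^n\times(-\infty,T)$, letting $r_0,\dots,r_n\to\infty$ gives $Du=0$, and then $\partial_tu=0$ by the equation.\qed

\section{Smoothness and growth corrections}\label{corr}
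\noindent Let $u$ and $Q_r\equiv Q_r(z_0)$ be as in Theorem \ref{mt}, and let $\mathcal C$ be the interior of $Q_{7r/8}$. We fix nonnegative kernels $\phi\in C^\infty_c(B_1\times(-1,0))$ and $\psi\in C_c^\infty(B_1)$ with integral one. For $0<\delta<r/8$ and $g\in L^1_{\loc}(\Omega_T)$ we set
$$
[g]_\delta(x,t):=\int_{\R^{n+1}}g(x+\delta y,t+\delta^2s)\phi(y,s)\,{\rm d}y\,{\rm d}s .
$$
This function is smooth in $\bar{\mathcal C}$, and its value at $z\in\mathcal C$ depends only on $g$ in $Q_\delta(z)\subset Q_r$. For $0<\eps<r/8$ we define
$$
\begin{cases}
\displaystyle\ \tilde A_\eps(z,\xi):=\int_{B_1}\big(A(z,\xi+\eps y)-A(z,\eps y)\big)\psi(y)\,{\rm d}y\\[10pt]
\ A^\eps(z,\xi):=[\tilde A_\eps(\cdot,\xi)]_\eps(z)+\eps(1+\snr\xi^2)^{q/2}\xi\\[5pt]
\ \Phi^\eps(z,\xi):=[\Phi(\cdot,\xi)]_\eps(z)+\eps\snr\xi^{q+2}.
\end{cases}
$$
The added term enlarges the gap between the growth rates, which is harmless because no gap condition is in force.

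\begin{lemma}\label{reg}
The pair $(\Phi^\eps,A^\eps)$ satisfies the assumptions of Section \ref{sa} in $\mathcal C$, with $q$ replaced by $q+2$ and $L$ replaced by a constant depending only on $\data$. The field $A^\eps$ satisfies the assumptions of Lemma \ref{std} with $\gamma=q+2$ and $C$ depending on $\eps$. Moreover, for every $M>0$,
\begin{equation}\label{conv}
\lim_{\eps\to0}\int_{\mathcal C}\sup_{\snr\xi\le M}\snr{A^\eps(z,\xi)-A(z,\xi)}\dz=0 .
\end{equation}
\end{lemma}
\begin{proof}
We examine the three operations in turn. By \eqref{cons} we have $\Psi(z,\xi+\eps y,\zeta+\eps y')\le c\Psi(z,\xi,\zeta)$ for $\snr y,\snr{y'}\le1$. A common shift of $\xi$ and $\zeta$ does not change $\xi-\zeta$, and the term $A(z,\eps y)$ cancels in \eqref{a2}. Hence $(\Phi,\tilde A_\eps)$ satisfies \eqref{p1}--\eqref{a3} with a larger $L$.

Apart from \eqref{a2}, all the conditions are affine in the pair $(\Phi,A)$ and invariant under translations in $z$. They are therefore preserved by $[\,\cdot\,]_\eps$. So is \eqref{a2}, by Jensen's inequality for the convex function $(X,Y)\mapsto X^mY^{1-m}$.

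Adding the terms of order $q+2$ does not affect \eqref{p2} or \eqref{a3}, gives \eqref{p1} with $q+2$, and preserves \eqref{a1} by Young's inequality. For \eqref{a2}, let $X:=[\Phi(\cdot,\xi-\zeta)]_\eps(z)$, $Y:=\eps\snr{\xi-\zeta}^{q+2}$ and $\Psi^\eps:=1+\Phi^\eps(z,\xi)+\Phi^\eps(z,\zeta)$. Since $Y\le c\Psi^\eps$,
$$
\langle A^\eps(z,\xi)-A^\eps(z,\zeta),\xi-\zeta\rangle\ge\frac1c\left(\frac{X^m}{(\Psi^\eps)^{m-1}}+Y\right)\ge\frac{(X+Y)^m}{c(\Psi^\eps)^{m-1}},
$$
and $X+Y=\Phi^\eps(z,\xi-\zeta)$. This proves the first assertion.

By \eqref{cons} we have $\snr{A(z,\xi)}\le c(1+\snr\xi)^q$. So the first summand of $A^\eps$ is smooth, and it is bounded, together with its first derivatives, by $c(\eps)(1+\snr\xi)^q$. It is also monotone in $\xi$. The second summand supplies the ellipticity required in Lemma \ref{std}.

Finally, $z\mapsto A(z,\cdot)$ belongs to $L^1(Q_r;C(\bar B_M,\R^n))$, and $\tilde A_\eps\to A$ in this space by dominated convergence and $A(z,0)=0$. Mollification in $z$ is an approximate identity in Bochner spaces, and \eqref{conv} follows.
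\end{proof}

\noindent We next show that the mollified gradient and flux of $u$ are controlled by $\Phi^\eps$. We set
$$
\sigma:=A(\cdot,Du),\qquad H_\delta:=[1+\Phi(\cdot,Du)]_\delta,\qquad N:=1+\frac{n+3}{p-1}.
$$
As $\Phi(\cdot,Du)\in L^1(Q_r)$, there is $\delta_0\in(0,r/8)$, depending on $u$, such that
\begin{equation}\label{Hd}
1\le H_\delta\le\delta^{-n-3}\quad\mbox{in }\ \mathcal C,\qquad\mbox{for }\ 0<\delta\le\delta_0 .
\end{equation}

\begin{lemma}\label{jen}
Let $0<\delta\le\delta_0$ and $0<\eps\le\delta^{N(q+2)}$. For all $z\in\mathcal C$ and $\zeta\in\R^n$,
\begin{equation}\label{j1}
\Phi^\eps\big(z,[Du]_\delta(z)\big)\le cH_\delta(z),\qquad\quad\snr{\langle[\sigma]_\delta(z),\zeta\rangle}\le cH_\delta(z)+c\Phi^\eps(z,\zeta),
\end{equation}
where $c\equiv c(\data)$.
\end{lemma}
\begin{proof}
If $\snr\zeta\le\delta^{-N}$, then $1+\snr\zeta\le(e+1/\delta)^N$ and $\eps\snr\zeta^{q+2}\le1$. By \eqref{p2}, for $z'\in Q_\delta(z)$ the numbers $1+\Phi(z',\zeta)$ and $1+\Phi(z,\zeta)$ differ at most by the factor $Le^{LN}$. Since $\eps\le\delta$, it follows that
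\begin{equation}\label{j2}
\frac1c\le\frac{1+\Phi^\eps(z,\zeta)}{1+\Phi(z',\zeta)}\le c\qquad\mbox{for }\ z'\in Q_\delta(z),\ \ \snr\zeta\le\delta^{-N}.
\end{equation}
Write $Du=V+W$, where $V=Du$ on $\{\snr{Du}\le\delta^{-N}\}$ and $V=0$ elsewhere. Jensen's inequality and \eqref{j2} give $\Phi^\eps(z,[V]_\delta(z))\le cH_\delta(z)$. By \eqref{cons} we have $\snr W\le\delta^{N(p-1)}\snr W^p\le L\delta^{n+3}\Phi(\cdot,Du)$, so $\snr{[W]_\delta}\le L$ by \eqref{Hd}. The first inequality in \eqref{j1} now follows from the first line of \eqref{cons}, applied to $\Phi^\eps$.

If $\snr\zeta\le\delta^{-N}$, the second inequality is obtained by averaging \eqref{a1} and using \eqref{j2}. If $\snr\zeta>\delta^{-N}$, then \eqref{cons} and \eqref{Hd} give $\snr{[\sigma]_\delta}\le cH_\delta\le c\snr\zeta^{p-1}$. Hence $\snr{\langle[\sigma]_\delta,\zeta\rangle}\le c\snr\zeta^p\le c\Phi^\eps(z,\zeta)$.
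\end{proof}

\section{Normalized Lipschitz bounds}\label{norm}
\noindent In this section cylinders have vertex at the origin. We consider a bounded weak solution of
\begin{equation}\label{neq}
\partial_tv-\diver G(x,t,Dv)=g\quad\mbox{in }\ Q_1,\qquad\mbox{with }\ \snr{Dv}\le1\ \mbox{ and }\ \snr g\le1 .
\end{equation}
We assume that, for some $\Lambda\ge1$ and $b\ge2$, the Carath\'eodory field $G$ satisfies
\begin{equation}\label{G}
\begin{cases}
\ \snr{G(z,\xi)}\le\Lambda\\[3pt]
\ \langle G(z,\xi)-G(z,\zeta),\xi-\zeta\rangle\ge\Lambda^{-1}\snr{\xi-\zeta}^b\\[3pt]
\ \snr{G(x_1,t,\xi)-G(x_2,t,\xi)}\le\Lambda\snr{x_1-x_2}^\alpha
\end{cases}
\end{equation}
whenever $\snr\xi,\snr\zeta\le1$. Constants in this section depend only on $(n,b,\alpha,\Lambda)$. We show that a solution with small oscillation has small gradient.

\begin{theorem}\label{flat}
Assume \eqref{neq}--\eqref{G}. There is $\theta\equiv\theta(b,\alpha)\in(0,1)$ such that
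$$
\nr{Dv}_{L^\infty(Q_{1/2})}\le c\Big(\osc_{Q_1}v\Big)^\theta .
$$
\end{theorem}

\noindent We fix a unit vector $\nu\in\R^n$ and, for $0<h\le1/8$, write
$$
\tau_hw(x,t):=w(x+h\nu,t)-w(x,t),\qquad\quad w_h:=\frac{\tau_hv}{h}.
$$
By \eqref{neq} and Lemma \ref{time}, there is a constant $c_*\ge1$ such that
\begin{equation}\label{wh}
\snr{w_h}\le1,\qquad\snr{w_h(z_1)-w_h(z_2)}\le\frac{c_*d(z_1,z_2)}{h}\qquad\mbox{in }\ Q_{3/4}.
\end{equation}
The first step is a fractional Caccioppoli inequality on the level sets of $w_h$.

\begin{lemma}\label{cac}
Let $0<h\le1/16$, $k\ge0$ and $1/2\le s\le3/4-\sqrt h$. Then
\begin{equation}\label{cacc}
\int_{Q_s}\snr{\tau_h(w_h-k)_+}^b\dz\le ch^{\alpha/2}\,\big|Q_{s+\sqrt h}\cap\{w_h>k\}\big| .
\end{equation}
\end{lemma}
\begin{proof}
Let $E:=Q_{s+\sqrt h}\cap\{w_h>k\}$. We choose a smooth function $0\le\eta\le1$ that equals one on $Q_{s+h}$ and vanishes near the parabolic boundary of $Q_{s+\sqrt h}$. Since $s\ge1/2$ and $\sqrt h-h\ge\sqrt h/2$, we can arrange that $\snr{D\eta}+\snr{\partial_t\eta}\le c/\sqrt h$. The function $\tau_hv$ solves
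$$
\partial_t\tau_hv-\diver\tau_h\big(G(\cdot,Dv)\big)=\tau_hg\qquad\mbox{in }\ Q_{3/4}.
$$
We test this equation with $\eta(\tau_hv-kh)_+=h\eta(w_h-k)_+$. This is justified by Steklov averages, as both $D\tau_hv$ and the flux are bounded. Dropping the nonnegative term at the final time, and using $0\le(w_h-k)_+\le1$ and $\eqref{G}_1$, we get
$$
\int_E\eta\big\langle\tau_h\big(G(\cdot,Dv)\big),\tau_hDv\big\rangle\dz\le\int_E\Big(\frac{h^2}{2}\snr{\partial_t\eta}+2\Lambda h\snr{D\eta}+2h\Big)\dz\le c\sqrt h\,\snr E .
$$
On the left we add and subtract $G(x,t,Dv(x+h\nu,t))$. By $\eqref{G}_{2,3}$ and $\snr{\tau_hDv}\le2$,
$$
\big\langle\tau_h\big(G(\cdot,Dv)\big),\tau_hDv\big\rangle\ge\Lambda^{-1}\snr{\tau_hDv}^b-2\Lambda h^\alpha .
$$
Finally, $hD(w_h-k)_+$ equals $\tau_hDv$ on $\{w_h>k\}$ and vanishes almost everywhere outside this set. The usual bound for finite differences therefore gives
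\begin{align*}
\int_{Q_s}\snr{\tau_h(w_h-k)_+}^b\dz&\le\int_{Q_{s+h}}\snr{hD(w_h-k)_+}^b\dz\\
&\le\int_E\eta\snr{\tau_hDv}^b\dz\le c\big(\sqrt h+h^\alpha\big)\snr E,
\end{align*}
and \eqref{cacc} follows because $\alpha\le1$.
\end{proof}

\noindent The second step passes from $w_{2h}$ to $w_h$ with a small additive error and no multiplicative loss. We set
$$
\beta:=\frac{\alpha}{4b},\qquad\quad J:=1+\left\lceil\frac{4(2n+5)}{\alpha}\right\rceil .
$$

\begin{lemma}\label{half}
There is $h_0\equiv h_0(n,b,\alpha,\Lambda)\in(0,1/16]$ with the following property. If $0<h\le h_0$, $\ell\ge0$ and $1/2+J\sqrt h\le s\le3/4$, then
$$
w_{2h}\le\ell\ \ \mbox{in }\ Q_s\qquad\Longrightarrow\qquad w_h\le\ell+Jh^\beta\ \ \mbox{in }\ Q_{s-J\sqrt h}.
$$
\end{lemma}
\begin{proof}
For $j\in\{0,\dots,J\}$ we define
$$
k_j:=\ell+jh^\beta,\qquad s_j:=s-j\sqrt h,\qquad E_j:=Q_{s_j}\cap\{w_h>k_j\}.
$$
We have to show that $E_J$ is empty. Let $j<J$ and $(x,t)\in E_{j+1}$. Since
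$$
w_h(x,t)+w_h(x+h\nu,t)=2w_{2h}(x,t)\le2\ell
$$
and $w_h(x,t)>\ell$, we have $w_h(x+h\nu,t)<\ell\le k_j$. It follows that
$$
\snr{\tau_h(w_h-k_j)_+}=w_h-k_j>h^\beta\qquad\mbox{in }\ E_{j+1}.
$$
Lemma \ref{cac}, applied with level $k_j$ and radius $s_{j+1}$, gives $h^{\beta b}\snr{E_{j+1}}\le ch^{\alpha/2}\snr{E_j}$, that is, $\snr{E_{j+1}}\le ch^{\alpha/4}\snr{E_j}$. After $J-1$ steps we arrive at
\begin{equation}\label{small}
\snr{E_{J-1}}\le ch^{(J-1)\alpha/4}\le ch^{2n+5}.
\end{equation}
Suppose that there is a point $\bar z\in E_J$, and let $\varrho:=h^2/c_*\le\sqrt h$. Then $Q_\varrho(\bar z)\subset Q_{s_{J-1}}$, and by \eqref{wh} we have $w_h>k_J-h\ge k_{J-1}$ in $Q_\varrho(\bar z)$. Thus $\snr{E_{J-1}}\ge\snr{Q_\varrho}\ge h^{2n+4}/c$. This contradicts \eqref{small} if $h_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
We may assume that $\omega:=\osc_{Q_1}v>0$. We decrease $h_0$ so that $J\sum_{i\ge1}(2^{-i}h_0)^{1/2}\le1/4$. Let $0<h\le h_0$. Then $w_h\le\omega/h$ in $Q_{3/4}$. We apply Lemma \ref{half} successively with the steps $h/2,h/4,\dots$, starting from $s=3/4$. The radii never drop below $1/2$, and we obtain
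$$
w_{2^{-l}h}\le\frac\omega h+J\sum_{i=1}^l(2^{-i}h)^\beta\le\frac\omega h+ch^\beta\qquad\mbox{in }\ Q_{1/2},\ \mbox{ for all }\ l\ge1 .
$$
As $l\to\infty$, the left-hand side converges to $\langle Dv,\nu\rangle$ in the sense of distributions. Letting $\nu$ range over a countable dense subset of the sphere, we conclude that
$$
\nr{Dv}_{L^\infty(Q_{1/2})}\le\frac\omega h+ch^\beta\qquad\mbox{for all }\ h\in(0,h_0].
$$
If $\omega^{1/(1+\beta)}\le h_0$, we take $h=\omega^{1/(1+\beta)}$ and get the claim with $\theta=\beta/(1+\beta)$. Otherwise the claim follows from $\snr{Dv}\le1$.
\end{proof}

\section{Intrinsic Lipschitz bounds}\label{lip}
\noindent We now prove the a priori version of Theorem \ref{mt}.

\begin{proposition}\label{apr}
Assume \eqref{p1}--\eqref{a3}, and let $u$ be a locally bounded weak solution of \eqref{eq}. Let $Q_R\Subset\Omega_T$ with $R\le1$, and suppose that $Du\in L^\infty(Q_R,\R^n)$. Then
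$$
\nr{\Phi(\cdot,Du)}_{L^\infty(Q_{2R/3})}\le c\Big(\frac{\mathcal N}{R}\Big)^{2q},\qquad\mbox{where }\ \mathcal N:=1+\osc_{Q_R}u+\nr f_{L^\infty(Q_R)}
$$
and $c\equiv c(\data)$.
\end{proposition}
\begin{proof}
For $s\le R$ we set $\mathcal M(s):=1+\nr{\Phi(\cdot,Du)}_{L^\infty(Q_s)}$, which is finite. Let $c_1:=Le^{4qL}$. Let $\kappa\in(0,(4\sqrt nLc_1)^{-1}]$ be a number that will be fixed in Step 4 in terms of $\data$, and put $\rho:=\mathcal N/\kappa$. Given radii $2R/3\le r_2<r_1\le R$, we claim that
\begin{equation}\label{claim}
\lambda:=\mathcal M(r_1)\ge\Big(\frac{\rho}{r_1-r_2}\Big)^{2q}\qquad\Longrightarrow\qquad\mathcal M(r_2)\le\frac\lambda2 .
\end{equation}
As $\mathcal M$ is nondecreasing, \eqref{claim} gives $\mathcal M(r_2)\le\mathcal M(r_1)/2+\rho^{2q}(r_1-r_2)^{-2q}$ in every case, and the proposition follows from Lemma \ref{iter}. We therefore assume the first inequality in \eqref{claim}. In particular,
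\begin{equation}\label{large}
\lambda\ge\rho^2\ge4\sqrt nLc_1 .
\end{equation}
In Steps 1--3 the constants depend on $\data$, but not on $\kappa$.

\smallskip\noindent\emph{Step 1: the intrinsic ellipsoid.} We fix $\bar z=(\bar x,\bar t)\in Q_{r_2}$ and set $d_0:=(r_1-r_2)\lambda^{-1/(2q)}$, so that $Q_{d_0}(\bar z)\subset Q_{r_1}$. Since $\log(e+1/d_0)\ge(\log\lambda)/(2q)$, condition \eqref{p2} yields
\begin{equation}\label{frozen}
\frac1{c_1}\le\frac{1+\Phi(z,\xi)}{1+\Phi(\bar z,\xi)}\le c_1\qquad\mbox{if }\ z\in Q_{d_0}(\bar z)\ \mbox{ and }\ 1+\snr\xi\le\lambda^2 .
\end{equation}
Consider the symmetric convex body
$$
K:=\{\xi\in\R^n\colon\Phi(\bar z,\xi)\le c_1\lambda\}.
$$
By \eqref{cons} we have $\snr{Du}\le L\lambda$ in $Q_{r_1}$. Hence \eqref{large} and \eqref{frozen} give
\begin{equation}\label{inK}
Du\in K\qquad\mbox{almost everywhere in }\ Q_{d_0}(\bar z).
\end{equation}
From \eqref{p1} and \eqref{cons} we also get $\bar B_{\lambda^{1/q}}\subset K\subset\bar B_{Lc_1\lambda}$. The matrix $S$ associated with $K$ by Lemma \ref{john} thus satisfies, in operator norm,
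\begin{equation}\label{S}
\nr{S^{-1}}\le\lambda^{-1/q},\qquad\quad1+\nr S\le1+\sqrt nLc_1\lambda\le\lambda^2 .
\end{equation}
If $\snr\nu=1$, then $S\nu/\sqrt n\in K$, while $S\nu$ is not an interior point of $K$. Therefore $c_1\lambda\le\Phi(\bar z,S\nu)\le n^{q/2}c_1\lambda$. By \eqref{frozen} and \eqref{S}, it follows that $\lambda/2\le\Phi(z,S\nu)\le c\lambda$ for $z\in Q_{d_0}(\bar z)$. Using \eqref{p1} once more, we find
\begin{equation}\label{round}
\frac\lambda2\snr\xi^q\le\Phi(z,S\xi)\le c\lambda\snr\xi\qquad\mbox{for }\ z\in Q_{d_0}(\bar z),\ \ \snr\xi\le1 .
\end{equation}

\smallskip\noindent\emph{Step 2: change of variables.} Let
$$
Z(y,s):=\big(\bar x+\rho S^{-1}y,\ \bar t+\rho^2\lambda^{-1}s\big).
$$
Since $q\ge2$, the assumption in \eqref{claim} gives $\rho\lambda^{-1/2}\le\rho\lambda^{-1/q}\le d_0$. By \eqref{S} we then have $\nr{\rho S^{-1}}\le d_0$, and $Z$ maps $Q_1(0)$ into $Q_{d_0}(\bar z)$. On $Q_1(0)$ we define
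$$
v:=\frac{u\circ Z}{\rho},\qquad G(y,s,\xi):=\frac1\lambda\,SA\big(Z(y,s),S\xi\big),\qquad g:=\frac\rho\lambda\,f\circ Z .
$$
As $S$ is symmetric, we have $SDv=(Du)\circ Z$ and, in the sense of distributions,
$$
\partial_sv=\frac\rho\lambda(\partial_tu)\circ Z,\qquad\quad\diver G(\cdot,Dv)=\frac\rho\lambda\big(\diver A(\cdot,Du)\big)\circ Z .
$$
Moreover, $\snr{Dv}\le1$ by \eqref{inK} and $K\subset S(\bar B_1)$, and $\snr g\le\rho^2/\lambda\le1$ by \eqref{large}. Thus $v$ satisfies \eqref{neq}. The choice of $\rho$ gives
\begin{equation}\label{oscv}
\osc_{Q_1(0)}v\le\kappa .
\end{equation}

\smallskip\noindent\emph{Step 3: structure of $G$.} Let $\snr\xi,\snr\zeta\le1$ and $z\in Q_{d_0}(\bar z)$. By \eqref{round},
$$
\Psi(z,S\xi,S\zeta)\le c\lambda,\qquad\quad\Phi(z,S\xi-S\zeta)\ge\Phi\Big(z,S\frac{\xi-\zeta}{2}\Big)\ge\frac{\lambda\snr{\xi-\zeta}^q}{2^{q+1}}.
$$
Since $\langle G(\cdot,\xi),\zeta\rangle=\lambda^{-1}\langle A(Z(\cdot),S\xi),S\zeta\rangle$, assumptions \eqref{a1} and \eqref{a2} become
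$$
\snr{G(\cdot,\xi)}\le c,\qquad\quad\langle G(\cdot,\xi)-G(\cdot,\zeta),\xi-\zeta\rangle\ge\frac{\snr{\xi-\zeta}^{qm}}{c}.
$$
In the same way, \eqref{a3}, \eqref{S} and $d_0\le\lambda^{-1/(2q)}$ give
$$
\snr{G(y_1,s,\xi)-G(y_2,s,\xi)}\le cd_0^\alpha\log(e+\lambda^2)\snr{y_1-y_2}^\alpha\le c\snr{y_1-y_2}^\alpha .
$$
Hence \eqref{G} holds with $b=qm$ and $\Lambda\equiv\Lambda(\data)$.

\smallskip\noindent\emph{Step 4: reabsorption.} Theorem \ref{flat} and \eqref{oscv} yield $\snr{Dv}\le c\kappa^\theta$ in $Q_{1/2}(0)$. By \eqref{round},
$$
\Phi(\cdot,Du)\le c_2\kappa^\theta\lambda\qquad\mbox{almost everywhere in }\ Z(Q_{1/2}(0)),
$$
with $c_2$ and $\theta$ depending only on $\data$. We fix $\kappa$ so small that $c_2\kappa^\theta\le1/4$. Since $\lambda\ge4$, we get $1+\Phi(\cdot,Du)\le\lambda/2$ almost everywhere in $Z(Q_{1/2}(0))$. This set is the product of an open ellipsoid centered at $\bar x$ with the interval $(\bar t-\rho^2/(4\lambda),\bar t\,]$, whose length does not depend on $\bar z$. As $\bar z$ ranges over $Q_{r_2}$, the interiors of these sets cover the interior of $Q_{r_2}$. Passing to a countable subcover proves \eqref{claim}.
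\end{proof}

\section{Approximation scheme and proof of Theorem \ref{mt}}\label{appr}
\noindent We return to the setting of Section \ref{corr}, and write $\mathcal N:=1+\osc_{Q_r}u+\nr f_{L^\infty(Q_r)}$.

\subsubsection*{Approximating problems} For $\delta\le\delta_0$ the function $[Du]_\delta$ is bounded in $\mathcal C$. By \eqref{conv} we can choose $\eps\equiv\eps(\delta)\le\delta^{N(q+2)}$ such that
\begin{equation}\label{choice}
\int_{\mathcal C}\snr{A^\eps(z,[Du]_\delta)-A(z,[Du]_\delta)}\dz\le\delta .
\end{equation}
Lemmas \ref{std} and \ref{reg} provide a solution $v_\delta$ of
\begin{equation}\label{vd}
\partial_tv_\delta-\diver A^\eps(z,Dv_\delta)=[f]_\delta\qquad\mbox{in }\ \mathcal C
\end{equation}
that agrees with $[u]_\delta$ on the parabolic boundary and has locally bounded gradient. Let $t_1$ be the initial time of $\mathcal C$. We test \eqref{vd} with
$$
\pm\Big(\pm v_\delta-\sup_{\mathcal C}\big(\pm[u]_\delta\big)-(t-t_1)\nr f_{L^\infty(Q_r)}\Big)_+ .
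$$
Since $\langle A^\eps(z,\xi),\xi\rangle\ge0$, both functions vanish, and so $\osc_{\mathcal C}v_\delta\le2\mathcal N$. By Lemma \ref{reg}, Proposition \ref{apr} applies to $v_\delta$ with $q+2$ in place of $q$ and with constants independent of $\delta$. We use it on $Q_{3r/4}(x_0,t)\Subset\mathcal C$ and let $t\uparrow t_0$. Recalling the second line of \eqref{cons}, we obtain
\begin{equation}\label{unif}
\nr{Dv_\delta}_{L^\infty(Q_{r/2})}\le c\Big(\frac{\mathcal N}{r}\Big)^{\mathtt d},\qquad\mathtt d:=\frac{2(q+2)}{p},
\end{equation}
with $c\equiv c(\data)$.

\subsubsection*{Convergence to the given solution} Mollifying \eqref{eq} gives $\partial_t[u]_\delta-\diver[\sigma]_\delta=[f]_\delta$ in $\mathcal C$. We subtract this from \eqref{vd} and test with $v_\delta-[u]_\delta$. This yields
\begin{equation}\label{l2}
\sup_{t_1<t<t_0}\int_{B_{7r/8}}\snr{v_\delta-[u]_\delta}^2(x,t)\dx\le2\int_{\mathcal C}(I_\delta)_+\dz,
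\end{equation}
where, abbreviating $\xi:=[Du]_\delta$ and $\zeta:=Dv_\delta$,
$$
I_\delta:=\langle[\sigma]_\delta-A^\eps(z,\zeta),\zeta-\xi\rangle .
$$
We estimate $I_\delta$ pointwise. Let $\mu\in(0,1)$. By Lemma \ref{jen}, and by \eqref{p1}, \eqref{a1} and \eqref{a2} for the pair $(\Phi^\eps,A^\eps)$,
\begin{align*}
\langle[\sigma]_\delta,\zeta\rangle&=\mu^{-1}\langle[\sigma]_\delta,\mu\zeta\rangle\le c\mu^{-1}H_\delta+c\mu^{p-1}\Phi^\eps(z,\zeta),\\
\langle A^\eps(z,\zeta),\xi\rangle&=\mu\langle A^\eps(z,\zeta),\xi/\mu\rangle\le c\mu^{-q-1}H_\delta+c\mu\Phi^\eps(z,\zeta),\\
-\langle[\sigma]_\delta,\xi\rangle&\le cH_\delta,\\
-\langle A^\eps(z,\zeta),\zeta\rangle&\le1-\Phi^\eps(z,\zeta)/c .
\end{align*}
Adding these inequalities and fixing $\mu\equiv\mu(\data)$ small, we get
$$
I_\delta\le cH_\delta-\Phi^\eps(z,\zeta)/c .
$$
At points where $I_\delta>0$ we thus have $I_\delta\le cH_\delta$ and $\Phi^\eps(z,\zeta)\le cH_\delta$. By \eqref{cons} and \eqref{j1}, also $\snr\zeta+\snr\xi\le cH_\delta$ at such points. On the other hand, the monotonicity of $A^\eps$ gives
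$$
I_\delta\le R_\delta\snr{\zeta-\xi},\qquad\mbox{where }\ R_\delta:=\snr{[\sigma]_\delta-A^\eps(z,[Du]_\delta)} .
$$
Altogether,
\begin{equation}\label{Ip}
(I_\delta)_+\le cH_\delta\min\{1,R_\delta\}.
\end{equation}
Now let $\delta\to0$ along a sequence for which $[Du]_\delta\to Du$ and $[\sigma]_\delta\to\sigma$ almost everywhere in $\mathcal C$. Then $A(\cdot,[Du]_\delta)\to\sigma$ almost everywhere, and $R_\delta\to0$ in measure by \eqref{choice}. The functions $H_\delta$ converge in $L^1(\mathcal C)$, so they are equi-integrable. By \eqref{Ip} and Vitali's theorem, the right-hand side of \eqref{l2} tends to zero. Hence $v_\delta\to u$ in $L^2(\mathcal C)$.

\subsubsection*{Proof of Theorem \ref{mt}} Estimate \eqref{main} follows from \eqref{unif} by weak* lower semicontinuity. As $Q_r$ is arbitrary, $Du$ is locally bounded in $\Omega_T$, and so is $A(\cdot,Du)$ by \eqref{cons}. Lemma \ref{time}, applied after a parabolic rescaling, shows that $u$ is locally Lipschitz continuous with respect to the distance $d$. The proof is complete.\qed

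\section{Orthotropic Schauder}\label{sch}
\noindent In this last section we prove Theorem \ref{t3}. We use the following result of Lee, Ok \& Stroffolini \cite[Theorem 1.4]{los26b}, on which Theorems \ref{t1}, \ref{t2} and \ref{mt} do not depend.

\begin{lemma}\label{los}
Let $2\le p_1\le\dots\le p_n<\infty$, and let $w\in W^{1,\infty}_{\loc}(\Omega)$ be a weak solution of \eqref{ell} with $a_i\equiv1$. There is $\alpha_0\equiv\alpha_0(n,p_n)\in(0,1)$ such that, if $B_{2R}\Subset\Omega$ and $x,y\in B_R$, then
$$
\snr{Dw(x)-Dw(y)}\le c(n)\max\big\{1,\nr{Dw}_{L^\infty(B_{2R})}\big\}^2\Big(\frac{\snr{x-y}}{R}\Big)^{\alpha_0}.
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\Omega'\Subset\Omega$ be open. By Theorem \ref{t2}, $M:=\nr{Du}_{L^\infty(\Omega')}$ is finite. Below, constants depend on $n$, $p_n$, $\alpha$, $L$ and $M$. We fix a ball $B_R\equiv B_R(x_0)\Subset\Omega'$ with $R\le1$, set $\bar a_i:=a_i(x_0)$, and let $w$ be the minimizer of
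$$
u+W^{1,1}_0(B_R)\ni w\mapsto\int_{B_R}\sum_{i=1}^n\frac{\bar a_i}{p_i}\snr{\partial_iw}^{p_i}\dx .
$$
It exists and is unique, by coercivity and strict convexity. Comparing $w$ with $u$ and with truncations of $w$, we find
\begin{equation}\label{wb}
\fint_{B_R}\snr{Dw}\dx\le c,\qquad\quad\osc_{B_R}w\le\osc_{B_R}u\le2MR .
\end{equation}
Theorem \ref{mt}, applied to $y\mapsto w(x_0+Ry)/R$, gives $\snr{Dw}\le c$ in $B_{R/4}$. The substitution $x_i=\bar a_i^{1/p_i}y_i$ removes the constant coefficients from the equation for $w$, so Lemma \ref{los} yields
\begin{equation}\label{dec}
\sup_{x,y\in B_\varrho}\snr{Dw(x)-Dw(y)}\le c\Big(\frac\varrho R\Big)^{\alpha_0}\qquad\mbox{for }\ 0<\varrho\le R/4 .
\end{equation}
The function $u-w$ is admissible in the Euler--Lagrange equation for $w$, because it has finite energy. It is also admissible in \eqref{ell}, because the flux of $u$ is bounded. Using $p_i\ge2$, \eqref{coef} and \eqref{wb}, we obtain
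\begin{align*}
\sum_{i=1}^n\fint_{B_R}\snr{\partial_i(u-w)}^{p_i}\dx&\le c\sum_{i=1}^n\fint_{B_R}\bar a_i\big(\snr{\partial_iu}^{p_i-2}\partial_iu-\snr{\partial_iw}^{p_i-2}\partial_iw\big)\partial_i(u-w)\dx\\
&=c\sum_{i=1}^n\fint_{B_R}\big(\bar a_i-a_i(x)\big)\snr{\partial_iu}^{p_i-2}\partial_iu\,\partial_i(u-w)\dx\le cR^\alpha .
\end{align*}
By H\"older's inequality, $\fint_{B_R}\snr{Du-Dw}\dx\le cR^{\alpha/p_n}$. Together with \eqref{dec}, this gives
$$
\fint_{B_\varrho}\Big|Du-\fint_{B_\varrho}Du\,{\rm d}y\Big|\dx\le c\Big(\frac\varrho R\Big)^{\alpha_0}+c\Big(\frac R\varrho\Big)^nR^{\alpha/p_n}
$$
for $\varrho\le R/4$. The same bound is trivial for $R/4<\varrho\le R$. We now take $\varrho=R^{1+\vartheta}$ with $\vartheta:=\alpha/(p_n(n+\alpha_0))$. The right-hand side becomes $c\varrho^{\alpha_*}$, where $\alpha_*:=\vartheta\alpha_0/(1+\vartheta)$. Campanato's characterization of H\"older spaces shows that $Du\in C^{0,\alpha_*}_{\loc}(\Omega',\R^n)$, and the proof is complete.
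\end{proof}

\end{document}
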